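# Finite-time blow-up for the unforced SQG equation from compactly supported $C^{1,\alpha}$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a classical, finite-energy solution of the inviscid surface quasi-geostrophic equation on $\mathbb R^2$, without forcing, that becomes singular in finite time. The datum is compactly supported, lies in the local well-posedness class $C^{1,\alpha}$ for a small $\alpha>0$, and is smooth outside one point.

## 1. Introduction

The SQG equation is
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=R\theta:=(\partial_2,-\partial_1)(-\Delta)^{-1/2}\theta\quad\text{on }\mathbb R^2. \tag{1.1}$$
It has unique local solutions in $H^3$ [CMT] and in $C^{1,\alpha}\cap L^2$ [W]. Whether classical finite-energy solutions can blow up has been open since the work of Constantin, Majda and Tabak [CMT].

**Best previous results.**

- For (1.1), He and Kiselev [HK] constructed solutions that either blow up or grow at least exponentially. Castro and Córdoba [CC] found singular solutions of infinite energy. Ill-posedness in $H^2$ and $C^k$ is proved in [CM, JK].
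- For less singular velocity laws, blow-up is known on the half-plane [KRYZ, Zl]. Jeon and Zlatoš obtained it for touching patches in the plane; see the account in [CDLM].
- Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [CDLM] proved blow-up of classical solutions in the plane. Their result needs an external force and a velocity law strictly more singular than (1.1).

We treat SQG itself, with no force and no boundary.

**Theorem.** There exist $\alpha\in(0,1)$, $T>0$ and a compactly supported $\theta_0\in C^{1,\alpha}(\mathbb R^2)$, smooth outside one point, such that the solution of (1.1) belongs to $C([0,T);C^{1,\alpha}\cap L^2)$ and
$$\int_0^T\|\nabla u\|_\infty\,dt=\int_0^T\|\nabla\theta\|_\infty\,dt=\infty .$$

By the scaling $\varepsilon\theta(\varepsilon t,x)$, the datum can be arbitrarily small. It also lies in $W^{s,p}$ for $1+2/p<s<1+\alpha$. The exponent $\alpha$ is small and is not computed. We make no claim about $C^\infty$ data, or about $H^s$ data with $s>2$.

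**Method.** We start from the scheme of Bourgain–Li [BL], in the form used by Kwon [Kw]. One creates a large Lagrangian deformation at a hyperbolic point and inserts a much smaller piece there. In a moving frame, the earlier pieces act on the new one as a linear flow.

We make this step reproduce itself. A deformation of size $K$ turns small data into a strong front and a strong filament. The front shears the filament and suppresses its instability, except in a narrow band of wave numbers. A wave in that band grows slowly and creates a new hyperbolic point, whose deformation exceeds $\exp((\log K)^3)$. The construction has stability constants and length scales that are only polynomial in $K$, and this gives Hölder data.

The instability of SQG filaments and its weakening by adverse shear are known in geophysics [HPGS, HA]. A cascade of filament instabilities was observed numerically in [SD]. Blow-up by infinitely many layers goes back to [CMZ]. Seeding all layers at time zero and correcting to exact solutions is also the strategy of the unforced Euler and IPM constructions [O, Zh]. Section 5 adapts Grenier's high-order approximation of unstable waves [G].

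We use standard local existence in $H^j$, with continuation as long as the $H^4$ norm is bounded, also in the presence of a smooth drift. We also use Calderón's estimate [Ca]:
$$\|[f,R]\partial_l w\|_2\le C\|\nabla f\|_\infty\|w\|_2. \tag{1.2}$$

## 2. The induction

Fix $T\le1$ and an integer $m\ge10$, both chosen later. For a smooth trace-free matrix $A(t)$, consider
$$\partial_t\theta+(Ax+R\theta+v)\cdot\nabla\theta=0, \tag{2.1}$$
where $v\in C([0,T];C_b^\infty)$ is divergence free. Norms include the supremum over time unless a time is indicated.

**Definition.** A smooth solution with $v=0$ is *$N$-stable with hole $\mathcal O_t$* if the following holds. Whenever $\|v\|_{C^m},\|\tilde v\|_{C^m}\le1/N$, the solution $\theta_v$ with the same datum exists on $[0,T]$, and
$$\operatorname{supp}\theta_v\subset B(0,N),\quad \|\theta_v\|_{H^m}\le N,\quad \nabla\theta_v(t)=0\text{ on }\mathcal O_t,\quad \|\theta_v-\theta_{\tilde v}\|_2\le N\|v-\tilde v\|_{C^1}.$$

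**Lemma 1 (gluing).** There is $C_*=C_*(m)$ with the following property for $N,N'\ge2$. Let $\theta^o$ be an $N$-stable solution of (1.1). Let $c(t)$ be a particle path with $|c|\le N$ and with $B(c,1/N)$ in the hole. Let $\theta^i$ be $N'$-stable for $A$, with hole $\mathcal O_t\subset B(0,N')$. Suppose that
$$|\nabla R\theta^o(c)-A|\le\varepsilon\le N'^{-C_*},\qquad r\le\varepsilon(NN')^{-C_*}.$$
Then the solution of (1.1) with datum $\theta^o(0,x)+r\theta^i(0,(x-c(0))/r)$ is $r^{-C_*}$-stable with hole $c+r\mathcal O_t$. It has the form $\theta_1(x)+r\theta_2((x-c)/r)$, and its velocity $u$ satisfies, together with $\theta_1,\theta_2$,
$$\|\theta_1-\theta^o\|_{H^4}\le r,\qquad \|\theta_2-\theta^i\|_{H^4}+\Big\|\frac{u(c+rx)-c'}r-Ax-R\theta^i\Big\|_{C^1(B(0,N'))}\le\varepsilon^{1/3}.$$

*Proof.* Add a drift with $\|v\|_{C^m}\le r^3$. Define $\theta_1,\theta_2$ by transporting the two parts of the datum with the total velocity. We argue by continuity in time, assuming $\operatorname{supp}\theta_2\subset B(0,2N')$ and $\nabla\theta_1=0$ on $B(c,1/(2N))$. Drifts defined on a shorter interval are extended constantly in time.

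The function $\theta_1$ solves (2.1) with $A=0$. Its drift is $v$ plus the inner velocity, whose stream function we cut off near $c$. The inner part has $L^1$ norm at most $N'^Cr^3$, so this drift is at most $(NN')^Cr^3$ in $C^m$. Stability gives the full hole for $\theta_1$, and $\|\theta_1-\theta^o\|_2\le(NN')^Cr^3$.

The function $\theta_2$ solves (2.1) with drift
$$r^{-1}[(R\theta_1+v)(c+rx)-R\theta^o(c)]-Ax,$$
whose stream function we cut off outside $B(0,2N')$. If $\nabla f=0$ on $B(c,1/N)$, the kernel of $R$ gives $\|Rf\|_{C^{m+1}(B(c,1/(2N)))}\le N^C\|f\|_2$. With Taylor's formula, the drift is therefore at most $N'^C\varepsilon$ in $C^m$. Stability of $\theta^i$ closes the continuity argument. Interpolation between $L^2$ and $H^m$ gives the stated bounds.

For two drifts at $C^1$ distance $d$, let $d_1,d_2$ be the $L^2$ distances of the components. Then
$$d_1\le(NN')^C(d+r^3d_2),\qquad d_2\le(NN')^Cr^{-1}(d+d_1).$$
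These imply the Lipschitz bound. ∎

**Hypothesis $H(K)$.** The function $\theta$ is an $N$-stable solution of (1.1), where $N=\exp\sqrt{\log K}$. It has a particle path $c$ with $|c|\le N$ and with $B(c,1/N)$ in the hole. For $A=\nabla u(c)$, there is a nonzero solution of $\xi'=A\xi$ with the following properties. Put $\tau=\xi/|\xi|$, $\nu=(-\tau_2,\tau_1)$ and
$$\rho=\frac{|\xi(t)|}{|\xi(T)|},\qquad\sigma=\frac{\rho'}\rho,\qquad \sigma_T=\sigma(T),\qquad b=\tau\cdot(A+A^{\mathsf T})\nu .$$

- **(H1)** We have $K^{-2}\le\rho\le1$ and $\sigma_T\ge1$. For some $t_*\in[0,T)$, we have $\rho\le K^{-1/2}$ on $[0,t_*)$ and $\sigma_T/3\le\sigma\le2\sigma_T$ on $[t_*,T]$.
- **(H2)** There is a smooth $b_0$ on $[t_*,T]$ with $0\le b_0\le N$, such that $b_0/\rho$ is nonincreasing and $\int_{t_*}^T|b+b_0|\le(\log K)^{-3}$.

**Proposition 2.** There are $m$ and $\alpha>0$ such that the following holds for large $K$. If $\theta$ satisfies $H(K)$, then some $\theta^+$ satisfies $H(K_+)$, with $K_+\ge\exp((\log K)^3)$, $t_*^+\ge T-K^{-1/200}$ and
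$$\|\theta^+-\theta\|_2\le K^{-1},\qquad \|\theta^+(t)-\theta(t)\|_{C^{1,\alpha}}\le K^{-1/10}\quad(t<t_*).$$
Moreover, $B(c(0),1/K)$ contains $c^+(0)$ and the support of $\theta^+(0)-\theta(0)$.

*Proof of the Theorem.* Take a nonzero $C_c^\infty$ datum that is odd in each variable, vanishes near $0$, and is nonnegative in the first quadrant. Then $\nabla u(t,0)=\operatorname{diag}(\sigma,-\sigma)$ with
$$\sigma(0)=\frac3{2\pi}\int\frac{x_1x_2}{|x|^5}\theta(0,x)\,dx>0.$$
Normalize $\sigma(0)=2$ and take $T$ small. By local theory, $H(K_0)$ holds for every large $K_0$, with $c=0$, $\tau=e_1$ and $t_*=b=b_0=0$.

Iterating Proposition 2 gives solutions $\theta^n$, with associated $K_n,c_n,A_n,\sigma_n$. They converge in $C([0,T'];C^{1,\alpha}\cap L^2)$, for each $T'<T$, to a solution $\theta$. Its datum is compactly supported and is smooth away from $\lim c_n(0)$.

We have $\|\theta-\theta^n\|_2\le2/K_n$ and $\|\theta^n\|_{H^m}\le K_n^{o(1)}$. Mollifying $\nabla u$ at $c_n(t)$ on the scale $K_n^{-1/4}$ gives
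$$\|\nabla u(t)\|_\infty\ge|A_n(t)|-1\ge\sigma_n(t)-1.$$
Hence $\int_0^T\|\nabla u(t)\|_\infty dt\ge\frac12\log K_n-1$ for all $n\ge1$.

Finally, $X(t)=\|\theta(t)\|_{C^{1,\alpha}}$ obeys the standard estimates
$$X(t)\le CX(0)e^{C\int_0^t(\|\nabla u\|_\infty+\|\nabla\theta\|_\infty)},\qquad \|\nabla u(t)\|_\infty\le C\big(1+\|\nabla\theta(t)\|_\infty\log(e+X(t))\big).$$
By Gronwall's inequality, $\int_0^T\|\nabla\theta\|_\infty$ must diverge too. ∎

The rest of the paper proves Proposition 2.

## 3. The moving frame and the parameters

We write $X\lesssim Y$ for $X\le K^{o(1)}Y$ as $K\to\infty$, uniformly in the data of $H(K)$. The symbol $O(\cdot)$ has its usual meaning. We choose a large constant $D$, then $M$, then $m$, then $\alpha$, and finally take $K$ large.

Differentiating (1.1) in time shows that the derivatives of $A,\sigma,b$ of order at most $m-3$ are bounded by $N^{C(m)}\lesssim1$.

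Set $x=\Phi(t)y=\rho y_1\tau+\rho^{-1}y_2\nu$. Then $\det\Phi=1$ and $\Phi^{-1}(A\Phi-\Phi')=b\rho^{-2}e_1\otimes e_2$. After transforming $v$, equation (2.1) becomes
$$\partial_t\theta+(\beta y_2e_1+R_t\theta+v)\cdot\nabla\theta=0,\qquad R_t=(\partial_2,-\partial_1)(-\rho^{-2}\partial_1^2-\rho^2\partial_2^2)^{-1/2}, \tag{3.1}$$
with $\beta=b/\rho^2$. Adding $f(t)\,\tau\otimes\nu$ to $A$ only adds $f/\rho^2$ to $\beta$. The components of $R_t$ are skew-adjoint and satisfy (1.2) with constant $C\rho^{-C}$.

Let $G(x)=\frac12\int_0^\infty e^{-s-x^2/4s}\,ds/s$ be the modified Bessel function of order zero. Put $\ell(x)=\log(x/2)+\gamma_{\rm Euler}$. We use these standard facts:

- Convolution with $G(\lambda|\cdot|)$ on $\mathbb R$ has symbol $\pi(\lambda^2+\zeta^2)^{-1/2}$.
- $G>0$ and $-1\le xG'(x)<0$. In particular, $G+\ell$ increases.
- Near $0$, $G+\ell=O(x)$ and $xG'=-1+O(x)$.
- At infinity, $G^{(j)}(x)\sim(-1)^j\sqrt{\pi/2x}\,e^{-x}$.

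Define
$$P=K^{1/100},\quad\lambda_*=\log P,\quad a_0=\ell(\lambda_*),\quad\gamma_0=G(\lambda_*),\quad S=\frac{D\sigma_T\log K}{\lambda_*\gamma_0^2},\quad\gamma=S\lambda_*\gamma_0,$$
$$h_0=\exp(-(\log K)^{2/3}),\qquad h_1=S^{-2}.$$
Then
$$\gamma_0=P^{-1+o(1)},\quad S=P^{2+o(1)},\quad\gamma=P^{1+o(1)},\quad\gamma\gamma_0/\sigma_T=D\log K.$$
Also $h_0^{-1}\lesssim1$, while $h_0$ is smaller than every fixed negative power of $N$ or of $\log K$.

In Sections 4 and 5 the background shear is
$$\beta=b/\rho^2-2a_0S/\rho. \tag{3.2}$$
A front will supply the second term in Section 6.

## 4. Linear theory of a flat filament

Let $g=g_h\ge0$ be a fixed smooth even bump, rescaled to have mass one and support in $[-h,h]$. Let $\Theta$ be compactly supported, with $\Theta'(y)=g(y-\frac12)-g(y+\frac12)$. We consider the steady solution $\pi\chi S\Theta(y_2)$ of (3.1), where
$$\chi=1,\ h_1\le h\le h_0,\qquad\text{or}\qquad0<\chi\le1,\ h=h_1. \tag{4.1}$$
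Its total velocity is $Ue_1$, with
$$U=\frac{\chi S}\rho\big(-2ay_2-\log|\cdot|*\Theta'\big),\qquad a=\frac1\chi\Big(a_0-\frac b{2S\rho}\Big).$$
A displacement $\eta$ of the level sets obeys, to first order,
$$\mathbf L\eta:=\partial_t\eta+U\partial_1\eta+\pi\chi S\,(R_t(\Theta'\eta))_2=0. \tag{4.2}$$

Consider the mode $e^{iky_1}$ with $k>0$. Negative $k$ follow by conjugation, and $k=0$ is trivial. Put $\lambda=k/\rho^2$, $\Omega=\chi S\rho\lambda$ and $\eta_\pm(s)=\eta(\pm(\frac12+s))$. Then
$$\eta_\pm'=\mp i\Omega(H\eta_\pm+J\eta_\mp), \tag{4.3}$$
where
$$Hf=Wf-G(\lambda|\cdot|)*(gf),\qquad Jf(s)=\int G(\lambda(1+s+s'))g(s')f(s')\,ds',$$
$$W(s)=-a(1+2s)+\int\log\frac{1+s+s'}{|s-s'|}\,g(s')\,ds'.$$
Both $H$ and $J$ are self-adjoint on $\mathcal H=L^2(g\,ds)$. Let $\mu$ be the bottom of the spectrum of $H$.

Call a time *late* if $\chi\ge\frac12$ and $S\rho\ge h_0^{-1/2}$. Let $E_k$ be the set of late times at which $K^{-1}\le\lambda\le\log K$ and $|\mu|\le10\gamma_0$.

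**Lemma 3.** The set $E_k$ is an interval, and $\gamma|E_k|\le CD\log K$. In both time directions, the propagator of (4.3) satisfies
$$\|\mathcal S_k(t,t')\|\le K^{C}\exp\big(C\gamma|E_k\cap[t',t]|\big), \tag{4.4}$$
with $C$ independent of $D$. If $\chi=1$ and $h=h_0$, then $E_k=\emptyset$ for $k\ge\frac32\lambda_*$, and
$$\|\mathcal S_k(t,t')\|\lesssim e^{C\gamma|t-t'|}\qquad\text{for }t,t'\ge T-6\gamma_0/\sigma_T. \tag{4.5}$$

*Proof.* The norm grows at rate at most $\Omega\|J\|\le S\rho\lambda G((1-2h)\lambda)$. This rate is $O(1)$ in each of the following ranges:

- $t<t_*$;
- $\lambda\le2/K$ or $\lambda\ge\log K$;
- $S\rho\le h_0^{-1/2}$ and $\lambda\ge\lambda_*/2$.

It is $O(\gamma)$ whenever $\lambda\ge\lambda_*-1$.

We may therefore assume $t\ge t_*$ and $K^{-1}\le\lambda\le\log K$. There $\rho$ increases, $\lambda'/\lambda=-2\sigma$ and $\int\sigma\le2\log K$. The ranges above and the cases below split time into a bounded number of intervals.

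Put $p_+=\eta_++\eta_-$, $p_-=-i(\eta_+-\eta_-)$ and $B_\pm=H\pm J$. Then $p_\pm'=\pm\Omega B_\mp p_\mp$. Let $\Pi$ be the projection onto constants in $\mathcal H$, and let $\Lambda=\log(1/h)$. Expanding the kernels gives
$$B_\pm=(\ell(\lambda)-a\pm G(\lambda))\Pi+(\mathcal L-a)(1-\Pi)+O(h(1+|a|+\lambda)). \tag{4.6}$$
Here $\mathcal Lf=-\int\log|s-s'|\,(f(s)-f(s'))g(s')\,ds'$. This operator is self-adjoint and annihilates constants. By scaling, it equals $\Lambda(1-\Pi)+O(1)$.

*Case A: either $\chi\le\frac12$, or both $S\rho\le h_0^{-1/2}$ and $\lambda\le\lambda_*/2$.* Here $S\rho h\le h^{1/2}$. Drop the remainder in (4.6), and replace $a$ by the nonincreasing function $\tilde a=(a_0+b_0/(2S\rho))/\chi$. This changes the generator by $O(h_0^{1/3}+|b+b_0|\log K)$.

The eigenvalues on constants become $\mu_\pm=\ell-\tilde a\pm G$. Monotonicity of $\ell+G$ gives
$$-\mu_-\ge-\mu_+\ge\tfrac13(\tilde a-a_0+\tfrac12),\qquad1\le\mu_-/\mu_+\le C\log K.$$
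With frozen coefficients, the modified system conserves
$$|\Pi p_+|^2+(\mu_-/\mu_+)|\Pi p_-|^2+\sum_\pm\|(1-\Pi)p_\pm\|^2.$$
The total variation of $\log(\mu_-/\mu_+)$ is at most
$$C\int\sigma+C\int\frac{|\tilde a'|}{\tilde a-a_0+1/2}\le C\log K.$$
Here we used $a_0\le\chi\tilde a\le K^3$ and $\tilde a-a_0+\frac12\ge\tilde a/(2a_0)$. By (H2), the discarded terms contribute a bounded factor. So the growth is at most $K^C$.

*Case B: late times.* Now $a-a_0/\chi$ and $a'$ are $O(h_0^{1/3})$, and $a+|\ell(\log K)|=o(\Lambda)$. By (4.6), the operators $H,B_\pm$ have simple lowest eigenvalues $\mu,\mu_\pm$, with eigenprojections $\Pi+O(h_0^{1/3})$. The rest of each spectrum lies at $(1+o(1))\Lambda$. Differentiating the kernels also gives
$$\mu=\ell(\lambda)-a_0/\chi+O(h_0^{1/3}),\qquad\mu'=-(2+o(1))\sigma,\qquad\|B_\pm'\|\le C\sigma. \tag{4.7}$$
This proves the assertions about $E_k$. On $E_k$ we have $\lambda\ge\lambda_*-1$, so the growth rate there is $O(\gamma)$.

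Off $E_k$, the numbers $\mu_\pm$ have the sign of $\mu$, and $|\mu_\pm|\ge c\min(1,|\mu|)$. Indeed:

- if $\lambda\ge\lambda_*-1$, then $\|J\|\le3\gamma_0$;
- if $\lambda_*/2\le\lambda\le\lambda_*-1$, then $\mu\le-1/(2\lambda_*)$ and $\|J\|\le P^{-1/3}$;
- if $\lambda\le\lambda_*/2$, then $\mu_\pm\le-\frac12$.

Define
$$Q_\pm=B_\pm\quad\text{if }\mu>0,\qquad Q_\pm=2\Lambda^{-2}B_\pm B_\mp B_\pm-B_\pm\quad\text{if }\mu<0.$$
In both cases $Q_+B_-=B_+Q_-$. So $Q=\sum_\pm\langle Q_\pm p_\pm,p_\pm\rangle$ is conserved when the coefficients are frozen.

We claim that $Q$ is comparable to $\sum\|T_\pm p_\pm\|^2$, where $T_\pm=|B_\pm|^{1/2}$. This is clear if $\mu>0$. If $\mu<0$, then $|\mu_+\mu_-|\le Ca_0\log K=o(\Lambda^2)$. The spectral description therefore gives
$$T_\pm B_\mp T_\pm=\Lambda^2(1-\Pi)+o(\Lambda^2),\qquad\|T_+T_-\|\le C\Lambda,\qquad\operatorname{sign}B_\pm=1-2\Pi+o(1).$$
Thus $T_\pm^{-1}Q_\pm T_\pm^{-1}=1+o(1)$, which proves the claim.

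Next, $\|T_\pm^{-1}B_\pm'T_\pm^{-1}\|\le C\sigma(1+|\mu|^{-1})$. The product rule and the bound on $T_+T_-$ give
$$|Q'|\le C\sigma(1+|\mu|^{-1})Q.$$
By (4.7) and $|\mu|\ge10\gamma_0$, this rate has integral $O(\log K)$. The spectra of $|B_\pm|$ lie in $[c\gamma_0,C\log K]$. This proves (4.4).

For (4.5), use the rate $O(\gamma)$ if $\lambda(T)\ge\lambda_*-1$ or $\lambda(T)\le1/K$. Otherwise use $Q$. In that case $|\mu|^{-1}\le C\log K$, and the time interval has length $\lesssim P^{-1}$. ∎

## 5. A growing wave

In this section $\chi=1$ and $h=h_0$. By (4.7), there is $k_0=\lambda_*+o(1)$ for which $\mu(T)=0$. For this mode, define $t_0$ by $\mu(t_0)=10\gamma_0$, and put $I=[t_0,T]$. Then $t_0>t_*$ and $|I|=(5+o(1))\gamma_0/\sigma_T$. On $I$,
$$\rho=1+o(1),\qquad\lambda=\lambda_*+o(1),\qquad\sigma=(1+o(1))\sigma_T.$$

### 5.1 The amplitude

Let $\varphi$ be the real normalized ground state of $H$, close to $1$ in $\mathcal H$. Put $\tilde\gamma=\langle J\varphi,\varphi\rangle=(1+o(1))\gamma_0$. For $Z=X+iY$, consider
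$$Z'=-i\Omega(\mu Z-\tilde\gamma\bar Z),\quad\text{that is,}\quad X'=\Omega(\tilde\gamma+\mu)Y,\quad Y'=\Omega(\tilde\gamma-\mu)X. \tag{5.1}$$
In the time variable $\int\Omega(\tilde\gamma+\mu)\,dt$, whose range has length $O(D\log K)$, this reads
$$\dot X=Y,\qquad\dot Y=\kappa X,\qquad\kappa=\frac{\tilde\gamma-\mu}{\tilde\gamma+\mu}\in[-1,1].$$
Since $|\tilde\gamma'|\lesssim\gamma_0$, the function $\kappa$ increases. Let $t_1$ be its zero, and let $Z_*=X_*+iY_*$ be the solution with $Z_*(t_1)=1$. Define
$$\delta(t)=\delta_0\quad(t\le t_1),\qquad\delta(t)=\delta_0X_*(t)\quad(t\ge t_1).$$
We fix $\delta_0$ as follows. With
$$\bar p=2a_0S,\qquad\bar q(t)=4S\lambda_*^2G(\lambda_*/2)\,\delta(t),\qquad\omega=\sqrt{\bar p\bar q},$$
we require $\omega(T)=\gamma(\log K)^3$. Thus $\delta(T)=P^{-3/2+o(1)}$.

We need three facts.

**(i)** *The function $\delta$ is nondecreasing and $\delta_0|Z_*|\le2\delta$. The forward propagator of (5.1) is $\lesssim\delta(t)/\delta(t')$.*

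Before $t_1$, the quantity $X^2+Y^2/|\kappa|$ increases, which gives $|Z_*|\le1$. Also $|\kappa|X^2+Y^2$ decreases, which bounds $Y$ forward in time, and then $X$ by integration.

After $t_1$ we have $0\le Y_*\le X_*$. By comparison, the solution with data $(1,0)$ at $t'$ has $X\le X_*(t)/X_*(t')$. The solution with data $(0,1)$ is $X_*(t)X_*(t')\int_{t'}^tX_*^{-2}$, the integral being in the new time. It obeys the same bound up to a factor $O(D\log K)$. Integration bounds $Y$.

**(ii)** *$\delta_0\le K^{-D/12}$.*

The set $\{\mu\le\gamma_0/4\}\cap I$ has length $(\frac18+o(1))\gamma_0/\sigma_T$. On it, $(X_*+Y_*)'\ge0.7\gamma(X_*+Y_*)$.

**(iii)** *$\delta'/\delta=(1+o(1))\gamma$ when $T-t\le\gamma^{-1}\sqrt{\log K}$.*

On the final interval of twice this length, $\kappa=1-o(1)$. Apply the Riccati equation $(Y/X)^{\cdot}=\kappa-(Y/X)^2$.

### 5.2 An approximate solution of arbitrary order

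Let $\mathbb T=\mathbb R/(2\pi/k_0)\mathbb Z$ and $\mathcal U=\{||y_2|-\frac12|<4h\}$. Let $\chi_0(y_2)$ be an even cutoff, supported in $\mathcal U$ and equal to $1$ where $||y_2|-\frac12|\le3h$. For small real $\eta$ on $\mathbb T\times\mathcal U$, put
$$z=y_2-\chi_0\eta,\qquad\theta[\eta]=\pi S\Theta(z),\qquad u[\eta]=\beta y_2e_1+R_t\theta[\eta],$$
$$\mathcal E(\eta)=\partial_t\eta+u[\eta]\cdot\nabla\eta-u[\eta]_2=:\mathbf L\eta+\mathcal N(\eta).$$
The term $\mathcal N$ is at least quadratic. The field
$$V[\eta]=u[\eta]+\chi_0\frac{\mathcal E(\eta)}{\partial_2z}e_2$$
transports $z$ where $\chi_0=1$. It therefore transports $\theta[\eta]$ everywhere.

We work with functions odd under $y\mapsto-y$, a class preserved by $\mathcal E$. For each Fourier mode, oddness means $\eta_-=-\bar\eta_+$.

**Lemma 4.** Let $D$ be large. For every $M$, if $m$ is large enough, there is a family of odd functions $\eta^\vartheta$, $0\le\vartheta\le1$, with $\eta^0=0$. They are smooth in $(y,\vartheta)$, and continuous and piecewise smooth in $t$. In the following bounds, $C^j$ norms include derivatives in $\vartheta$.

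1. $\|\mathcal E(\eta)\|_{C^8}\le K^{-M-1}$ on $[0,T]$.
2. On $I$, $\|\eta(t)\|_{C^j}\lesssim\delta(t)$. Near the upper front, $\eta$ differs from $2\vartheta\delta_0\operatorname{Re}(Z_*\varphi e^{ik_0y_1})$ by $\lesssim P^{-1/2}\delta(t)$ in $C^j$.
3. On $[0,t_0]$, $\|\eta\|_{C^j}\le K^{C(j+1)}\delta_0$, with $C$ independent of $D$ and $M$.

*Proof.* **The interval $I$.** Let $f$ be a constant multiple of $\delta$. Write $F\in\mathcal C(f)$ if
$$\|\partial_t^i\partial_\vartheta^lF(t)\|_{H^j(\mathbb T\times\mathcal U)}\lesssim P^if(t)$$
for all fixed $j,l$, and for $i$ up to a fixed finite order. Each iteration below uses one time derivative. This determines $m$.

We first record elliptic bounds. Let $H_n,J_n$ be the operators at frequency $nk_0$, and put $\Pi_\varphi=\langle\cdot,\varphi\rangle\varphi$. The symbol $(\lambda^2+\zeta^2)^{-1/2}$ decreases in $\lambda$, so $H_n\ge H_2\ge\frac12$ for $n\ge2$. Also $H_1+\Pi_\varphi\ge\frac12$.

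On $|s|<4h$ we have $W\ge1$, and convolution with $G(n\lambda|\cdot|)$ gains one derivative uniformly in $n$. A solution of $H_n\psi=F$ in $\mathcal H$ therefore extends to $|s|<4h$ by
$$\psi=W^{-1}\big(F+G(n\lambda|\cdot|)*(g\psi)\big).$$
Induction on $j$ gives $\|\psi\|_{H^j}\lesssim\|F\|_{H^j}$. The same argument extends and bounds $\varphi$ and $(H_1+\Pi_\varphi)^{-1}$. Their time derivatives are $\lesssim1$, by the resolvent identity and the spectral gap. Finally, $n\Omega J_n$ and its time derivatives are $\lesssim P$ on each $H^j$.

*Claim. For $F\in\mathcal C(Pf)$ there is $\eta\in\mathcal C(f)$, linear in $F$, with $\mathbf L\eta-F\in\mathcal C(f)$.*

On the upper front, mode $n$ of $\mathbf L\eta$ is $\partial_t\eta_n+in\Omega(H_n\eta_n-J_n\bar\eta_n)$. Take $\eta_0=\int_{t_0}^tF_0$. For $n\ge2$ take $\eta_n=(in\Omega H_n)^{-1}F_n$. These latter modes sum to an element of $\mathcal C(f/P)$, so their residual is in $\mathcal C(f)$.

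For $n=1$ take $\eta_1=Z\varphi+\psi$. Here $Z$ solves (5.1) with source $\langle F_1,\varphi\rangle$ and $Z(t_0)=0$, and
$$\psi=(i\Omega)^{-1}(H_1+\Pi_\varphi)^{-1}(1-\Pi_\varphi)(F_1+i\Omega\bar ZJ_1\varphi).$$
Fact (i) and $|I|\lesssim P^{-1}$ give $Z\in\mathcal C(f)$, and hence $\psi\in\mathcal C(f/P)$. The residual is $Z\partial_t\varphi+\partial_t\psi-i\Omega J_1\bar\psi\in\mathcal C(f)$. This proves the claim.

Start with the same formula for $n=1$, taking $F=0$ and $Z=\vartheta\delta_0Z_*$. Its linear residual is in $\mathcal C(\delta)$. Since $S\delta(T)\lesssim P^{1/2}$, Taylor's formula gives
$$\eta,\tilde\eta\in\mathcal C(\delta),\quad\eta-\tilde\eta\in\mathcal C(f)\quad\Longrightarrow\quad\mathcal N(\eta)-\mathcal N(\tilde\eta)\in\mathcal C(P^{1/2}f).$$
So the first full residual is in $\mathcal C(P^{1/2}\delta)$. If a residual is in $\mathcal C(P^{1-i/2}\delta)$, the claim gives a correction in $\mathcal C(P^{-i/2}\delta)$. The next residual is then in $\mathcal C(P^{1-(i+1)/2}\delta)$. Finitely many steps prove assertions 1 and 2 on $I$.

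**The interval $[0,t_0]$.** No $E_{nk_0}$ meets $[0,t_0)$. Hence (4.4) bounds the backward solution of $\mathbf L\eta=F$ in $L^2(|\Theta'|dy)$, with loss $K^C$. Reading (4.2) as a transport equation gives the same bound in $L^2(\mathbb T\times\mathcal U)$.

The derivatives $\partial_1$ and $\partial_\vartheta$ commute with $\mathbf L$. In the transport equation for $\partial_2^i\eta$, every source other than $\partial_2^iF$ is $\lesssim K^C\sum_{l<i}\|\partial_1\partial_2^l\eta\|_2$. Define
$$|\eta|_j=\sup_{t,\vartheta}\sum_{i_1+i_2+l\le j}K^{-C_1i_2}\|\partial_1^{i_1}\partial_2^{i_2}\partial_\vartheta^l\eta\|_2,$$
with $C_1$ a large absolute constant. In these norms the backward problem loses a factor $K^C$, with $C$ independent of $j$ and $D$. For $j\ge4$ and functions of size at most $K^C\delta_0$, the product rule gives
$$|\mathcal N(\eta)-\mathcal N(\tilde\eta)|_j\lesssim K^C(|\eta|_{j+1}+|\tilde\eta|_{j+1})\,|\eta-\tilde\eta|_{j+1}.$$
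Starting from $\eta^{(0)}=0$, solve $\mathbf L\eta^{(i+1)}=-\mathcal N(\eta^{(i)})$ backward, with the value at $t_0$ constructed above. For $D$ large, each step gains a factor $K^C\delta_0\le K^{-1}$. Finitely many steps finish the proof. ∎

### 5.3 The hyperbolic point

The field $u[\eta^1]$ is odd, so it vanishes at $0$. Write
$$\mathsf B(t)=\nabla u[\eta^1](t,0)=\begin{pmatrix}d&-p\\-q&-d\end{pmatrix}.$$

**Lemma 5.** On $[0,t_1]$ we have $|p|\le K^5$ and $|d|+|q|\le K^{-20}$. On $[t_1,T]$,
$$|p-(2a_0-c_h)S/\rho|+|d|+|q|\lesssim1,\qquad q=(1+o(1))\bar q,$$
where $c_h=4+o(1)$ is independent of time.

*Proof.* The flat flow contributes only $p=(2a_0-c_h)S/\rho-b/\rho^2$, where $c_h=2\int g(s)(\frac12+s)^{-1}ds$. The first assertion follows from Lemma 4 and fact (ii).

On $[t_1,T]$, the leading wave has stream function
$$-\frac{4S}\rho\,\delta(t)\cos(k_0y_1)\int G(\lambda(\tfrac12+s))\varphi g\,ds$$
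on the line $y_2=0$. This gives $q=(1+o(1))\bar q$, and it contributes $\lesssim S\delta P^{-1/2}\lesssim1$ to the other entries.

The remaining part of $\theta[\eta^1]$ is $\lesssim SP^{-1/2}\delta\lesssim1$. Its zero mode affects only $p$. Its nonzero modes reach the origin with an additional factor $\lesssim P^{-1/2}$, because their kernels are evaluated at distance at least $\frac12-4h$. Their contribution to $q$ is therefore $\lesssim P^{-1/2}\bar q$. ∎

### 5.4 Linear stability

**Lemma 6.** Let $(\theta,V)$ be either $(\theta[\eta^\vartheta],V[\eta^\vartheta])$ or a flat filament (4.1) with its velocity. Solutions on $\mathbb R^2$ of
$$\partial_tw+V\cdot\nabla w+R_tw\cdot\nabla\theta=0 \tag{5.2}$$
satisfy $\|w(t)\|_2\le K^{C(D)}\|w(t')\|_2$ for $t\ge t'$.

*Proof.* Write $w=f-\pi\chi S\Theta'(z)\zeta$. Here $f$ is the transport of $w(t')$ by $V$, whose divergence is $O(1)$. Near the fronts, $\zeta$ solves
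$$(\partial_t+V\cdot\nabla)\zeta=R_tw\cdot\nabla z,\qquad\zeta(t')=0.$$
For a flat filament this is $\mathbf L\zeta=(R_tf)_2$, and Lemma 3 applies.

For the wave, use the coordinates $(y_1,z)$ and the space $L^2(|\Theta'(z)|dy_1dz)$. The equation becomes
$$\mathbf L\zeta+e\,\partial_1\zeta+\mathcal B\zeta=R_tf\cdot\nabla z,\qquad e=V_1-U(z).$$
Both $\|e\|_{C^1}$ and $\|\mathcal B\|$ are $\lesssim P^{1/2}$ on $I$, and at most $K^C\delta_0$ before $t_0$. To bound $\mathcal B$, conjugate $R_t$ by the maps $y\mapsto y-s\chi_0\eta e_2$, $0\le s\le1$. The derivative in $s$ is a conjugate of the commutator of $R_t$ with the generating vector field, so (1.2) applies.

Let $\Pi_{\rm hi}$ project onto $|k|\ge\log K$. Include $\Pi_{\rm hi}e\partial_1\Pi_{\rm hi}$ in the unperturbed operator. The high-frequency block then has bounded growth, by integration by parts and the bound on $\Omega\|J\|$. The rest of $e\partial_1$ has norm $O(\|e\|_{C^1}\log K)$.

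On $I$, the perturbation has time integral $\lesssim P^{-1/2}$. So (4.5) and Duhamel's formula give growth at most $K^{CD}$.

Before $t_0$ we use periodicity: the equation couples only frequencies in the same class $k+k_0\mathbb Z$. At most four frequencies in a class have a nonempty exceptional interval. On that class, (4.4) therefore holds with $E_k$ replaced by a union of four such intervals. Since $K^C\delta_0\le1$, Duhamel's formula and Gronwall's inequality give growth at most $K^{CD}$, uniformly over classes. ∎

## 6. Compactly supported layers

We use two smooth families $(\theta^\vartheta,V^\vartheta,z^\vartheta)$, $0\le\vartheta\le3$.

**The filament family** has $\beta$ given by (3.2). As $\vartheta$ crosses $[0,1]$, raise $\chi$ from $0$ to $1$ with $h=h_1$. On $[1,2]$, raise $h$ to $h_0$. On $[2,3]$, turn on the wave of Lemma 4. Use parametrizations that are constant near the junctions.

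**The front family** has $\beta=b/\rho^2$ and $z=y_2$. Fix a smooth $g_1\ge0$ of mass one supported in $[1,2]$. Let $\Theta_1$ be compactly supported, with
$$\Theta_1'=g_1-g_2,\qquad g_2(y)=K^{-1}g_1(y/K).$$
Define $S_1$ by $S_1\int\Theta_1'(y)\,dy/y=-2a_0S$. Put $\theta^\vartheta=\pi\chi S_1\Theta_1(y_2)$, where $\chi$ rises from $0$ to $1$ on $[0,1]$, and let $V^\vartheta$ be its total velocity. At full amplitude, the shear at $y_2=0$ is exactly (3.2).

The front also satisfies the conclusion of Lemma 6. Write $w=f-\pi\chi S_1g_1\zeta$, where
$$(\partial_t+V\cdot\nabla)\zeta=(R_tw)_2,\qquad(\partial_t+V\cdot\nabla)f=\pi\chi S_1g_2(R_tw)_2.$$
The operator $(R_t)_2$ is skew-adjoint and has norm at most $1$. Therefore
$$\tfrac d{dt}\|\sqrt{g_1}\zeta\|_2\le C\|f\|_2,\qquad\tfrac d{dt}\|f\|_2\le CK^{-1}S_1^2\big(\|f\|_2+\|\sqrt{g_1}\zeta\|_2\big),$$
and $S_1^2\le K$.

Both families thus have the following properties, with exponents independent of $M$.

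- **(F1)** We have $\theta^0=0$, $\operatorname{supp}\theta^\vartheta\subset\{|y_2|\le2K\}$ and $\|\theta\|_{C^j_{y,\vartheta}}\le K^{C_j}$. The field $V^\vartheta$ transports $\theta^\vartheta$, and is within $K^{-M}$ of $\beta y_2e_1+R_t\theta^\vartheta$ in $C^6$.
- **(F2)** Equation (5.2) has $L^2$ growth at most $K^C$.
- **(F3)** For $\vartheta\le2$, $z=y_2$ and $V$ is a shear. For $\vartheta\ge2$, $\theta$ is a fixed function of $z$, whose derivative is supported in a closed set $\Sigma\subset\{|z|\ge0.4\}$. The function $z$ is transported where $\operatorname{dist}(z,\Sigma)\le h_0$. Moreover,
$$\|z-y_2\|_{C^3}\le h_0^2,\qquad\int_0^T\sup_{y,\vartheta}|Z_1V_1|\,dt\le1,\qquad Z_1:=\partial_1-\frac{\partial_1z}{\partial_2z}\partial_2.$$

The last integral is small because $S\delta(T)|I|\lesssim P^{-1/2}$ and $\delta_0\le K^{-D/12}$.

Put $L=K^M$. Fix a smooth even function $\vartheta(\cdot)$, nonincreasing on $[0,\infty)$. Let it equal $3$ on $[0,2]$, $2$ on $[3,5]$, and $0$ on $[6,\infty)$. Substituting $\vartheta=\vartheta(y_1/L)$ into either family defines $\theta_L,V_L,z_L$.

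**Lemma 7.** Let $M\ge M_0(D)$. The solution $\theta$ of (3.1) with $v=0$ and datum $\theta_L(0)$ satisfies $\|\theta-\theta_L\|_{H^4}\le L^{-1/4}$. On $|y_1|\le L$, its velocity is within $L^{-1/5}$ of $\beta y_2e_1+R_t\theta^3$ in $C^1$. In the variable $x=\Phi y$, it is $K^{C(m,M)}$-stable with hole $\Phi\{|y_1|<L,\ |y_2|<\frac14\}$.

*Proof.* Allow a drift with $\|v\|_{C^m}\le1/L$ in the $y$ variables. Until the last step, exponents $C$ are independent of $M$ and $m$.

**Step 1: the residual.** The kernel of $R_t$ is bounded by $K^C|y-y'|^{-2}$. Freezing $\vartheta$ at $y_1$ changes $\theta_L(y')$ by at most $K^C\min(1,|y_1-y_1'|/L)$, and only on a strip of width $4K$. The same holds for derivatives. Hence
$$\|\beta y_2e_1+R_t\theta_L-V_L\|_{C^5}\le K^CL^{-1}\log L.$$
The support of $\theta_L$ has area $O(KL)$. So its residual in (3.1) is at most $L^{-1/3}$ in $H^4$.

**Step 2: supports and an adapted frame.** Assume, as a bootstrap hypothesis, that $\|\theta-\theta_L\|_{H^4}\le L^{-1/4}$. Let $\bar u$ be the total velocity, and let $D_t=\partial_t+\bar u\cdot\nabla$. Then $\|\bar u-V_L\|_{C^2}\le K^CL^{-1/4}$. On
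$$\mathcal D_t=\{|y_2|<3K\}\cap\big(\{\operatorname{dist}(z_L,\Sigma)<h_0\}\cup\{|y_1|>4L\}\big),$$
property (F3) gives $\|D_tz_L\|_{C^1}\le K^CL^{-1/4}$. Also $|\bar u_1|\le K^C$ there. Following particles shows that $\nabla\theta$, like $\nabla\theta_L$, stays supported in $\mathcal D_t$. This gives the hole and the support bound.

In the coordinates $(y_1,z_L)$, put $Z_1=\partial_{y_1}$ and $Z_2=K^{-C_2}\partial_z$. Choose $C_2$ so that $|Z_2\bar u_1|\le1$. Then
$$[Z_i,D_t]=(Z_i\bar u_1)Z_1+K^{C_2}(Z_iD_tz_L)Z_2.$$
By (F3), the suprema of these coefficients over $\mathcal D_t$ have time integral $O(1)$.

**Step 3: a derivative estimate.** Let $j\ge1$. Suppose that $\nabla f$ is supported in $\mathcal D_t$, that $\|\nabla\bar\theta\|_{C^1}\le K^C$, and that
$$D_t\nabla^jf+\nabla\bar u\star\nabla^jf+(R_t\nabla^jf)\cdot\nabla\bar\theta=F_j.$$
Here $\star$ denotes the terms of $\nabla^j(\bar u\cdot\nabla f)$ with exactly one derivative on $\bar u$. We claim that
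$$\|\nabla^jf\|_2\le K^{C_j}\big(\|\nabla^jf(0)\|_2+\|F_j\|_2+\|\nabla^{j-1}f\|_2\big). \tag{6.1}$$

Perform an energy estimate on the components $f_{\mathbf i}=\nabla^jf(Z_{i_1},\dots,Z_{i_j})$. The $\star$ terms combine with $D_tZ_i$ into the commutators of Step 2, so they cost a bounded factor. By (1.2), moving the coefficients of the $Z_i$ through $R_t$ costs $K^{C_j}\|\nabla^{j-1}f\|_2$.

By skew-adjointness, the remaining term is
$$\int f_{\mathbf i}\,R_tf_{\mathbf i}\cdot\nabla\bar\theta=\frac12\sum_l\int f_{\mathbf i}\,[\partial_l\bar\theta,(R_t)_l]f_{\mathbf i}.$$
Write the last factor $f_{\mathbf i}$ as a divergence plus a lower-order term. Then (1.2) bounds this integral by $K^{C_j}\|f_{\mathbf i}\|_2\|\nabla^{j-1}f\|_2$. This proves (6.1).

**Step 4: an $L^2$ estimate.** Suppose that
$$D_tw+R_tw\cdot\nabla\bar\theta=F,\qquad w(0)=0,$$
where $w$ is supported in $|y_2|\le3K$ and $\|\bar\theta-\theta_L\|_{H^4}\le L^{-1/4}$. Take a smooth partition $\sum_i\phi_i(y_1)^2=1$ at scale $L^{1/2}$. Freeze $\vartheta=\vartheta_i$ on $\operatorname{supp}\phi_i$. Then $\phi_iw$ solves (5.2) for this parameter, with source
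$$\phi_iF+\phi_i(V^{\vartheta_i}-\bar u)\cdot\nabla w+(V^{\vartheta_i}\cdot\nabla\phi_i)w+\phi_iR_tw\cdot\nabla(\theta^{\vartheta_i}-\bar\theta)+[R_t,\phi_i]w\cdot\nabla\theta^{\vartheta_i}.$$
The last four terms are at most $K^CL^{-1/4}\|w\|_{H^1}$ in $\ell^2_iL^2$. For the commutator, use Schur's test on the strip and the bound
$$\|\phi_i(y_1)-\phi_i(y_1')\|_{\ell^2_i}\le C\min(1,L^{-1/2}|y_1-y_1'|).$$
Property (F2) now gives
$$\|w\|_2\le K^C\big(\|F\|_2+L^{-1/4}\|w\|_{H^1}\big). \tag{6.2}$$

**Step 5: conclusion.** Apply (6.2), and (6.1) with $j=4$, to $w=\theta-\theta_L$ and $\bar\theta=\theta_L$. The product rule gives
$$\|F_4\|_2\le L^{-1/3}+K^C(\|w\|_{H^3}+\|w\|_{H^4}^2).$$
Interpolate $H^3$ between $L^2$ and $H^4$. For large $M$ we obtain $\|w\|_{H^4}\le K^CL^{-1/3}$, which closes the bootstrap.

For two drifts, apply (6.2), and (6.1) with $j=1$, to $w=\theta_v-\theta_{\tilde v}$. Here $\bar\theta=\theta_{\tilde v}$ and $F=(\tilde v-v)\cdot\nabla\theta_{\tilde v}$. This gives the Lipschitz bound.

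For $5\le j\le m$, apply (6.1) with $f=\bar\theta=\theta$. Now $\|F_j\|_2\le K^{C_j}(1+\|\theta\|_{H^{j-1}})^2$. Induction gives $\|\theta\|_{H^m}\le K^{C(m,M)}$. Returning to $x$ costs only powers of $K$. ∎

## 7. Proof of Proposition 2

### 7.1 Inserting the layers

Fix $D$, then a sufficiently large $M$, then $m$ as in Lemma 4. By Lemma 7, the filament layer is $K^C$-stable for the background $A_f=A-2a_0S\rho\,\tau\otimes\nu$. Choose $\varepsilon$ to be a sufficiently large negative power of $K$, admissible in Lemma 1 for this inner layer.

First glue a front layer into $\theta$ along $c$. Lemma 7 allows its length to be any large power of $K$, with no further condition on $m$. In its coordinates, the resulting velocity is within any prescribed negative power of $K$, in $C^1$, of the ideal shear flow.

The particle $c_1$ starting at $c(0)$ therefore stays in the hole, surrounded by a ball of radius $K^{-C}$. We can also arrange that the velocity gradient along $c_1$ is within $\varepsilon$ of $A_f$.

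Now glue the filament along $c_1$, at a scale $r=K^{-C}$. The resulting solution $\theta^+$ of (1.1) is $K^C$-stable. In the coordinates $x=c_1+r\Phi y$, its hole contains $\{|y|<\frac14\}$, and there its velocity is
$$u[\eta^1]+O(L^{-1/5})\quad\text{in }C^1. \tag{7.1}$$
Taking both gluing scales small gives the assertions about the $L^2$ norm and the initial support.

Let $t<t_*$, so that $\rho\le K^{-1/2}$. In the variable $x=\Phi y$, we have $\partial_\nu=\rho\partial_2$ and $\partial_\tau=\rho^{-1}\partial_1$. The first two $y_2$ derivatives of either $\theta_L$ are $\lesssim Sh_1^{-2}=K^{1/10+o(1)}$. Derivatives of order at most two that involve $y_1$ are at most $K^C(\delta_0+L^{-1})$.

Thus each exact layer, before scaling, has gradient at most $K^{-1/3}$ in $C^1_x$. After scaling by $r$, its $C^{1,\alpha}$ norm is at most $CK^{-1/3}r^{-\alpha}+Kr$. Both scales are fixed powers of $K$, so a fixed small $\alpha$ gives the required bound. Lemma 1 controls the change in the outer solution.

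### 7.2 The new particle

We find a particle that stays near $y=0$. Consider $y'=\mathsf By+f$ on $[t_1,T]$, with $y_1(t_1)=y_1(T)=0$. By Lemma 5, we have $1\le p\le K$, $q\ge0$ and $\int|d|\le1$ there. Integrating
$$(y_1y_2)'=-py_2^2-qy_1^2+f_1y_2+f_2y_1$$
gives $\int py_2^2\le\|f\|_\infty\int(|y_1|+|y_2|)$. The first equation gives $\|y_1\|_\infty\le C(\int p|y_2|+\|f\|_\infty)$. Together with the second equation, these imply $\|y\|_\infty\le K^C\|f\|_\infty$.

The boundary problem is therefore uniquely solvable. The bound extends backward to $[0,t_1]$, by Lemma 5 and the norm $|y_1|+K^{10}|y_2|$. Its exponent is independent of $M$.

By (7.1) and the contraction principle, $\theta^+$ has a particle path $c^+$ with $|y|\le K^CL^{-1/5}$ on $[0,T]$. For large $M$, the velocity gradient along it is $\mathsf B+O(K^{-20})$. We absorb this error into $d,p,q$.

### 7.3 The new deformation

Define $t_2$ by $\omega(t_2)=\gamma\log K$. By fact (iii), $T-t_2=O(\gamma^{-1}\log\log K)$, and $\omega'/\omega=(\frac12+o(1))\gamma$ on $[t_2,T]$. Put $\varsigma=\omega/\bar p\lesssim P^{-1}$.

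Let $\upsilon$ solve the linearized particle equation in the $y$ coordinates, with $\upsilon(t_2)=(1,-\varsigma(t_2))$. On $[t_2,T]$, the normalized slope $n=-\upsilon_2/(\varsigma\upsilon_1)$ satisfies
$$n'=\omega\big[(1+o(1))-(1+o(1))n^2\big]+O(\gamma)n.$$
Since $\gamma=o(\omega)$, we get $n=1+o(1)$.

Take $\xi_+=\Phi\upsilon$. Its angle with $\tau$ is $\phi=-(1+o(1))\varsigma$. In the basis $(\tau,\nu)$, the symmetric part of the physical velocity gradient is
$$\begin{pmatrix}\sigma+d&e\\e&-\sigma-d\end{pmatrix},\qquad e=-\tfrac12(\rho^2p+\rho^{-2}q).$$
Consequently, on $[t_2,T]$,
$$\sigma_+=(\sigma+d)\cos2\phi+e\sin2\phi=(1+o(1))\omega, \tag{7.2}$$
$$b_+=2e\cos2\phi-2(\sigma+d)\sin2\phi,\qquad|b_++(2a_0-c_h)S\rho|\lesssim1. \tag{7.3}$$

On $[t_1,t_2]$, use the norm $|\upsilon_1|+|\upsilon_2|/\varsigma(t_2)$. Its logarithmic derivative is $O(\gamma\log K)$, and $\gamma|I|=O(D\log K)$. On $[0,t_1]$ the propagator is polynomially bounded in both directions. Hence
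$$\big|\log|\xi_+(t)|\big|=O(D(\log K)^2)\qquad(t\le t_2).$$
For $t\ge t_2$, integration of (7.2) gives
$$\log|\xi_+(t)|=(2+o(1))\,\omega(t)/\gamma+O(\log K).$$

Put $K_+=|\xi_+(T)|$, so that $\log K_+=(2+o(1))(\log K)^3$. Define $t_*^+\in(t_2,T)$ by $|\xi_+(t_*^+)|=K_+^{1/2}$. Then $\omega(t_*^+)=(\frac12+o(1))\omega(T)$. This proves (H1). It also gives $T-t_*^+\le|I|\le K^{-1/200}$.

For (H2), take $b_0^+=(2a_0-c_h)S\rho$. The ratio $b_0^+/\rho_+$ decreases, because $\sigma_+>\sigma$. By (7.3),
$$\int_{t_*^+}^T|b_++b_0^+|\lesssim P^{-1},$$
which is smaller than $(\log K_+)^{-3}$.

Finally, the stability constant, the inverse radius of the hole, $|c^+|$ and $b_0^+$ are all at most $K^C\le\exp\sqrt{\log K_+}$. So $\theta^+$ satisfies $H(K_+)$. This proves Proposition 2 and the Theorem. ∎
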